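\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\id}{id}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title[Generic triviality of centralizers]{Generic triviality of centralizers for area-preserving and symplectic diffeomorphisms of finite regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer $r \geq 2$, we prove that a $C^r$-generic area-preserving diffeomorphism of a compact surface, with or without boundary, commutes with no $C^r$ diffeomorphism other than its own iterates. We then extend this to symplectic diffeomorphisms of any closed symplectic manifold. This settles the symplectic case of Smale's twelfth problem in every finite regularity; it was known for $r = 1$. For $r = \infty$ we obtain partial results.
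\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main results}
Let $(M,\omega)$ be a compact, connected symplectic manifold of positive dimension, which is either closed or a surface with smooth boundary. Denote by $\Diff^r(M,\omega)$ the group of $C^r$ diffeomorphisms preserving $\omega$, with the $C^r$ topology. Denote by $\Ham(M,\omega)$ the group of time-one maps of smooth Hamiltonians that are locally constant on $\partial M$ at each time, and by $\Ham^r(M,\omega)$ its closure in $\Diff^r(M,\omega)$. A $C^r$ diffeomorphism $f$ has \textbf{trivial centralizer} if every $C^r$ diffeomorphism of $M$ commuting with $f$, symplectic or not, equals $f^n$ for some $n \in \bZ$.

Smale's twelfth problem \cite{Smale} asks whether every diffeomorphism can be $C^r$-approximated by one with trivial centralizer. The conservative version of the question is taken up in \cite{Burslem05, BCW08}. Kopell \cite{Kopell} solved the problem on the circle for $r \geq 2$. Bonatti--Crovisier--Wilkinson solved it for $r = 1$, first for symplectic and volume-preserving maps \cite{BCW08} and then for arbitrary maps \cite{BCW09}. Theirs has remained the strongest general theorem; see \cite{Petkovic} for a recent discussion. For $r \geq 2$ and dimension at least two, there are results under hyperbolicity assumptions \cite{PY, Burslem04, Fisher, RV}, and Burslem \cite{Burslem05} obtained partial results for area-preserving maps of the sphere. The theorems below make no assumption on the dynamics.

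\subsubsection{Compact surfaces}
Our starting point is the smooth closing lemma. It was proved for closed surfaces in \cite{AI, CGPZ, EH}. Pirnapasov--Prasad \cite{PP} carried it over to surfaces with boundary by capping off the boundary circles and extending the map across the caps. The resulting dense set of periodic orbits gives a set on which every symmetry of a generic map can be located exactly. We use this to prove the following.

\begin{thm}\label{thm:surface}
Let $M$ be a compact, connected surface with an area form $\omega$ and possibly empty boundary, and let $r \geq 2$ be an integer. A $C^r$-generic element of $\Diff^r(M,\omega)$ has trivial centralizer. The same holds in $\Ham^r(M,\omega)$.
\end{thm}

\subsubsection{Closed symplectic manifolds}
No smooth closing lemma is known in higher dimensions. Nevertheless, each of its two uses in the proof of Theorem~\ref{thm:surface} has a substitute.

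\begin{thm}\label{thm:closed}
Let $(M,\omega)$ be any closed, connected symplectic manifold, and let $r \geq 2$ be an integer. A $C^r$-generic element of $\Diff^r(M,\omega)$ has trivial centralizer. The same holds in $\Ham^r(M,\omega)$.
\end{thm}

\subsection{Applications to smooth maps}
We do not prove Theorems~\ref{thm:surface} and \ref{thm:closed} for $r = \infty$. We do obtain two restrictions on the centralizer of a $C^\infty$-generic map. The first comes from the generic equidistribution theorems of \cite{Prasad, PP}.

\begin{thm}\label{thm:abelian}
Let $M$ be a surface, and let $f$ be a $C^\infty$-generic element of $\Diff^\infty(M,\omega)$. The $C^1$ diffeomorphisms commuting with $f$ form an abelian group, and each of them preserves the area measure.
\end{thm}

The second says that the derivatives of a non-trivial symmetry cannot be bounded, by any rule prescribed in advance, in terms of those of $f$. Embed $M$ in a Euclidean space, and write $\|g\|_k$ for the $C^k$ norm of a map $g: M \to M$.

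\begin{thm}\label{thm:tame}
Let $(M,\omega)$ be as in Theorem~\ref{thm:surface} or \ref{thm:closed}, and fix continuous functions $\Phi_k: [0,\infty) \to [0,\infty)$ for $k \geq 1$. For a $C^\infty$-generic $f \in \Diff^\infty(M,\omega)$, the following holds. If a smooth diffeomorphism $g$ commutes with $f$ and satisfies $\|g\|_k \leq \Phi_k(\|f\|_k)$ for all large $k$, then $g$ is an iterate of $f$.
\end{thm}

\subsection{Outline of proofs}

\subsubsection{Surfaces}
As in \cite{Kopell, PY, Burslem05, BCW09}, the argument has a local part and a global part. Let $g$ commute with a generic map $f$. Distinct periodic orbits of $f$ have distinct linear invariants, so $g(p) = f^{n(p)}(p)$ at each interior periodic point $p$. By the closing lemma these points are dense. This is the local part.

The global part is to bound $n(p)$ independently of $p$. In \cite{BCW09} this is done by $C^1$-small perturbations that make the first derivatives of $f^n$ large along every orbit. Such perturbations are not $C^r$-small, and invariant circles may cut $M$ into infinitely many regions, on which $n(p)$ could take different values.

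The main new step is to work with the $r$-th derivative instead. We \emph{mark} a short segment of a periodic orbit by changing $D^rf$ by a fixed small amount $\delta$ in tiny balls around its points. As the balls shrink, the perturbed maps stay within $O(\delta)$ of $f$ in $C^r$ and converge to $f$ in $C^{r-1}$. A symmetry whose $C^r$ norm is bounded must then move the marked segment onto a set that meets a marked segment (\S\ref{subsec:marking}). The length of the segment depends only on $\delta$ and on the bound, and any finite number of orbits can be marked at once. An orbit with no suitable segment is uniformly hyperbolic, and there $n(p)$ is bounded for a more classical reason (\S\ref{subsec:hyperbolic}).

A Baire category argument now shows that every symmetry of a generic map is a $C^1$ limit of its iterates. This step uses the compactness of a Lipschitz version of the centralizer, an idea taken from \cite{BCW09}. A second use of the closing lemma shows that the iterates of a generic map have no accumulation points.

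\subsubsection{Higher dimensions}
Here we mark orbits that need not be periodic, and we tell the marks apart by shrinking them one at a time. To exclude accumulation of iterates, we adjust the flux and apply the Arnold conjecture. The adjustment is modeled on the approximation by rational maps in \cite{CGPZ, PP}.

\section{Preliminaries}

From now on $r \geq 2$ is an integer, $\dim M = 2d$, and $M^\circ$ is the interior of $M$. We let $\cG^\infty$ stand for either $\Diff^\infty(M,\omega)$ or $\Ham(M,\omega)$, and $\cG^r$ for its closure in $\Diff^r(M,\omega)$. These are Baire spaces.

\subsection{Capping off and the closing lemma}
We use the following results. Part (a) is \cite[Proposition~4.1]{PP}. Parts (b) and (c) are due to \cite{AI, CGPZ, EH} and \cite{Prasad} respectively when $M$ is closed, and to \cite{PP} otherwise.

\begin{thm}\label{thm:input}
Suppose that $M$ is a surface.
\begin{enumerate}[(a)]
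\item If $\partial M \neq \emptyset$, then gluing disks of equal area to the boundary circles gives a closed symplectic surface $\Sigma \supset M$ to which every element of $\Diff^\infty(M,\omega)$ extends as a smooth area-preserving diffeomorphism.
\item The periodic points of a $C^\infty$-generic element of $\cG^\infty$ are dense.
\item For a $C^\infty$-generic element of $\Diff^\infty(M,\omega)$, the normalized area measure is a weak limit of convex combinations of invariant probability measures on periodic orbits.
\end{enumerate}
\end{thm}

If $M$ is closed, set $\Sigma = M$. In either case we write $\omega$ for the symplectic form of $\Sigma$. Fix a compatible Riemannian metric on $\Sigma$, so that $|\omega(u,v)| \leq |u||v|$.

\subsection{Smoothing}

\begin{lem}\label{lem:smoothing}
The group $\Diff^\infty(M,\omega)$ is dense in $\Diff^r(M,\omega)$.
\end{lem}

\begin{proof}
For closed $M$ this is due to Zehnder \cite{Zehnder}. Locally, a map $f \in \Diff^r(M,\omega)$ has a generating function $W$ of class $C^{r+1}$. One replaces $W$ by $W + \chi(W' - W)$, where $\chi$ is a cutoff function and $W'$ is smooth and $C^{r+1}$-close to $W$. This preserves smoothness where it already holds, so finitely many such replacements make $f$ smooth.

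It remains to check that a replacement can preserve the boundary of a surface. Use collar coordinates $(s,t)$ in the source and $(S,T)$ in the target, with $s, S \geq 0$ and $\omega = ds \wedge dt = dS \wedge dT$. At a boundary point $\partial S/\partial t = 0$, so $\partial S/\partial s \neq 0$ and $(t,S)$ are local coordinates on the graph of $f$. The closed form $s\,dt + T\,dS$ equals $dW$ for a $C^{r+1}$ function $W(t,S)$. Invariance of the boundary means that $W(t,0)$ is constant, and we take it to be zero. It suffices to use $W'(t,S) - W'(t,0)$ in place of $W'$.
\end{proof}

\subsection{Admissible maps}
A map $f \in \cG^\infty$ is \textbf{admissible} if it has the following two properties.
\begin{enumerate}[(A1)]
\item If $p \in M^\circ$ and $f^n(p) = p$ with $n \neq 0$, then $1$ is not an eigenvalue of $Df^n(p)$.
\item Distinct periodic orbits in $M^\circ$ with the same minimal period have linearized return maps with distinct traces.
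\end{enumerate}

Admissibility is $C^\infty$-generic. Property (A1) is part of the conservative Kupka--Smale theorem \cite{Robinson}, which uses only local Hamiltonian perturbations. Given (A1), a compact subset of $M^\circ$ contains finitely many orbits of each period. A small Hamiltonian perturbation fixing an interior periodic point can multiply its linearized return map by any symplectic matrix near the identity. The trace is a non-constant analytic function on the connected group $\mathrm{Sp}(2d,\bR)$, so finitely many traces can be made distinct, and this condition is open. Exhausting $M^\circ$ and the set of periods gives (A2).

\begin{lem}\label{lem:orbits}
If $f$ is admissible, then every $C^1$ diffeomorphism $g$ commuting with $f$ maps each periodic orbit in $M^\circ$ to itself.
\end{lem}

\begin{proof}
The image of the orbit is a periodic orbit in $M^\circ$ with the same minimal period, and $Dg$ conjugates the two linearized return maps. Now apply (A2).
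\end{proof}

\subsection{Compact families of symmetries}
Let $e_1, e_2 \in \bR^{2d}$ be the unit vectors along the first pair of conjugate coordinates, so that the standard symplectic form takes the value $1$ on $(e_1,e_2)$. Fix a $C^\infty$-compact family $\cA$ of symplectic embeddings into $\Sigma$ of a small closed ball centered at $0 \in \bR^{2d}$, with two properties:
\begin{itemize}
\item $D\varphi(0)$ is an isometry for every $\varphi \in \cA$;
\item every unit vector in $T\Sigma$ equals $D\varphi(0)e_1$ for some $\varphi \in \cA$.
\end{itemize}
Such a family is obtained from finitely many Darboux charts by composing with translations and with linear symplectic maps from a compact set.

For $K \geq 1$, let $\cK_K$ be the set of $C^{r-1}$ diffeomorphisms $g$ of $M$ with $\|Dg^{-1}\| \leq K$ that satisfy the following. In any pair of charts from $\cA$, the derivative $D^{r-1}g$ is locally Lipschitz, and $Dg, \ldots, D^rg$ have norm at most $K$ almost everywhere. By the Arzel\`a--Ascoli theorem, $\cK_K$ is compact in the $C^{r-1}$ topology. Every $C^r$ diffeomorphism lies in some $\cK_K$.

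Let $d_1$ be a metric defining the $C^1$ topology. For $\epsilon > 0$ and $F \in \cG^r$, set
$$\cS_{K,\epsilon}(F) := \{g \in \cK_K \,|\, gF = Fg \text{ and } d_1(g, F^n) \geq \epsilon \text{ for all } n \in \bZ\}.$$
The next lemma is immediate from the compactness of $\cK_K$.

\begin{lem}\label{lem:limit}
Suppose that $F_k, F \in \cG^r$, that $F_k \to F$ in $C^1$, and that $g_k \in \cS_{K,\epsilon}(F_k)$. Then a subsequence of $(g_k)$ converges in $C^{r-1}$ to an element of $\cS_{K,\epsilon}(F)$.
\end{lem}

In particular, the set
$$\cB(K,\epsilon) := \{F \in \cG^r \,|\, \cS_{K,\epsilon}(F) \neq \emptyset\}$$
is closed in $\cG^r$.

\subsection{Reduction to two propositions}
Call $f$ \textbf{rigid} if $f^{n_k} \to \id$ in $C^1$ for some sequence of non-zero integers $n_k$. Let $\cH \subset \cG^r$ be the set of maps having a periodic point in $M^\circ$ whose linearized return map has an eigenvalue off the unit circle and does not have the eigenvalue $1$. This set is open. It contains no rigid map, because its elements have infinite order and satisfy $\sup_M \|Df^n\| \to \infty$ as $|n| \to \infty$.

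\begin{prop}\label{prop:main}
For all $K \geq 1$ and $\epsilon > 0$, the set $\cB(K,\epsilon)$ has empty interior in $\cG^r$.
\end{prop}

\begin{prop}\label{prop:rigid}
Every rigid element of $\cG^r$ is a $C^r$ limit of elements of $\cH \cap \cG^\infty$.
\end{prop}

We prove both propositions for surfaces in \S\ref{sec:surfaces} and for closed manifolds in \S\ref{sec:closed}.

\begin{proof}[Proof of Theorems~\ref{thm:surface} and \ref{thm:closed}]
By Lemma~\ref{lem:smoothing}, the two choices of $\cG^r$ are the two spaces in the statements. The set $\cH \cup (\cG^r \setminus \overline{\cH})$ is open and dense, and by Proposition~\ref{prop:rigid} it contains no rigid map. Together with Proposition~\ref{prop:main}, this shows that a generic $f \in \cG^r$ is not rigid and lies in none of the sets $\cB(K,1/m)$ with $K, m \in \mathbb{N}$.

Let $g$ be a $C^r$ diffeomorphism commuting with such an $f$. Then $g \in \cK_K$ for some $K$, so $\inf_n d_1(g,f^n) = 0$. If $g$ were not an iterate of $f$, there would be distinct integers $n_k$ with $f^{n_k} \to g$ in $C^1$. Then $f^{n_{k+1}-n_k} \to \id$ in $C^1$, and $f$ would be rigid.
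\end{proof}

\section{Symmetries along individual orbits}

Throughout this section $f \in \cG^\infty$. If $\partial M \neq \emptyset$, we extend $f$ to $\Sigma$ by Theorem~\ref{thm:input}(a) and keep the same name for the extension. Note that $M^\circ$ is an open invariant subset of $\Sigma$.

\subsection{A dichotomy}

\begin{defn}
Let $Q > 0$. A \textbf{$Q$-segment} of length $n \geq 1$ consists of points $x_j = f^j(x_0) \in M^\circ$ and non-zero vectors $v_j = Df^j(x_0)v_0$, for $0 \leq j \leq n$, such that $x_0, \ldots, x_{n-1}$ are distinct and
\begin{equation}\label{eq:segment}
\sum_{j=0}^{n-1} |v_j|^{r+1} > Q\big(|v_0|^{r+1} + |v_n|^{r+1}\big).
\end{equation}
\end{defn}

We use the letter $\sigma$ both for a segment and for the set $\{x_0, \ldots, x_{n-1}\}$. For an integer $N \geq 1$, let $\Lambda_N$ be the set of $x \in \Sigma$ such that
$$\max_{|j| \leq N} |Df^j v| \geq 2|v|$$
for every tangent vector $v$ based at a point of the orbit of $x$. This set is compact and invariant.

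\begin{lem}\label{lem:dichotomy}
Suppose that $N > 1 + 2^{r+3}Q^2$. Every orbit in $M^\circ \setminus \Lambda_N$ with at least $2N$ points contains a $Q$-segment of length at most $2N$.
\end{lem}

\begin{proof}
There is a unit vector $v$ based on the orbit such that $w_j := |Df^jv|^{r+1} < 2^{r+1}$ for $|j| \leq N$. We claim that $\sum_{0 \leq j < b} w_j > 2Qw_b$ for some $1 \leq b \leq N$. If not, then $w_b \geq w_0/(2Q) = 1/(2Q)$ for all such $b$. It follows that
$$w_N \geq \frac{1}{2Q}\sum_{0 \leq j < N} w_j \geq \frac{N-1}{4Q^2} > 2^{r+1},$$
which is false.

In the same way, $\sum_{a < j \leq 0} w_j > 2Qw_a$ for some $-N \leq a \leq -1$. Both sums are at most $\sum_{a \leq j < b} w_j$, so this last sum exceeds $Q(w_a + w_b)$. The vectors $Df^jv$ with $a \leq j \leq b$ form the required segment.
\end{proof}

\subsection{Uniformly hyperbolic orbits}\label{subsec:hyperbolic}
We use the following criterion of Sacker--Sell, Selgrade and Ma\~n\'e \cite{SS, Selgrade, Mane}. \emph{Let $X$ be a compact invariant set of a diffeomorphism $f$ such that $f|_X$ is chain recurrent. If no non-zero tangent vector based in $X$ has a bounded orbit under $Df$, then $X$ is a hyperbolic set.}

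Let $X_N$ be the closure of the set of recurrent points in $\Lambda_N$. The restriction of $f$ to $X_N$ is chain recurrent. A non-zero vector over $\Lambda_N$ cannot have a bounded orbit: an iterate whose norm exceeds half the supremum would violate the definition of $\Lambda_N$. Hence $X_N$ is hyperbolic. Its stable and unstable bundles have rank $d$, since $f$ is symplectic.

The next lemma is a uniform version of a familiar fact about centralizers on hyperbolic sets; compare \cite{PY, Burslem05, RV}. For the standard hyperbolic theory in its proof, see \cite{KH}.

\begin{lem}\label{lem:hyperbolic}
Let $f$ be admissible, and fix $N$ and $K$. There is an $N'$ with the following property. If $g \in \cK_K$ commutes with $f$ and $p \in \Lambda_N \cap M^\circ$ is periodic, then $g(p) = f^m(p)$ for some $|m| \leq N'$.
\end{lem}

\begin{proof}
There are constants $C \geq 1$ and $\lambda > 1$ such that
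\begin{equation}\label{eq:hyperbolic}
|Df^ju| \geq C^{-1}\lambda^j \quad\text{and}\quad |Df^{-j}u| \leq C\lambda^{-j}
\end{equation}
for all $j \geq 0$ and all unit unstable vectors $u$ over $X_N$. There is also an $\eta > 0$ such that the local unstable manifold of $x$ meets the local stable manifold of $y$ transversely whenever $x, y \in X_N$ are at distance less than $\eta$. Choose $N_1$ so that any set of more than $N_1$ points of $\Sigma$ contains two points at distance less than $\eta$.

Let $O$ be the orbit of $p$, and let $\ell$ be its cardinality. If $\ell \leq N_1$, Lemma~\ref{lem:orbits} gives the conclusion with $|m| \leq N_1$.

Otherwise there are distinct points $x, y \in O$ and a transverse intersection point $z$ of $W^u(x)$ and $W^s(y)$. Since $x \neq y$, the point $z$ is not periodic. The union $\Gamma$ of $O$ and the orbit of $z$ is a compact hyperbolic set. It lies in $M^\circ$, because $M^\circ$ is open and invariant. Close up long pieces of the orbit of $z$ into periodic pseudo-orbits. The shadowing lemma then gives periodic orbits converging to $\Gamma$ in the Hausdorff distance.

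By Lemma~\ref{lem:orbits}, $g$ preserves these orbits, and therefore $g(\Gamma) = \Gamma$. As $g(O) = O$, we get $g(z) = f^m(z)$ for some $m \in \bZ$. The map $h := f^{-m}g$ commutes with $f$, so it fixes the points $f^{-j\ell}(z)$. These converge to $x$ inside the local unstable manifold of $x$. Consequently $h(x) = x$, which means that $g = f^m$ on $O$. Moreover, $Dh(x)$ fixes any limit $u$ of the unit directions from $x$ to these points, and $u$ is an unstable vector. Thus $|Df^mu| = |Dg\,u|$ lies in $[K^{-1},K]$, and \eqref{eq:hyperbolic} gives $|m| \leq \log(CK)/\log\lambda$.
\end{proof}

\subsection{Marking a segment}\label{subsec:marking}
Write $q$ for the first coordinate on $\bR^{2d}$. Choose a smooth function supported in the open unit ball whose Hamiltonian vector field equals $(q^r/r!)\,e_2$ near the origin, and let $\Psi^t$ be its flow. For $\delta, \rho \in (0,1]$, define
$$\psi_{\delta,\rho}(z) := \rho\,\Psi^{\delta\rho^{r-1}}(z/\rho).$$
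This is a Hamiltonian diffeomorphism supported in the ball of radius $\rho$. There are constants $c, C > 0$, independent of $\delta$ and $\rho$, such that
\begin{align}
\psi_{\delta,\rho}(z) &= z + \delta\,\frac{q^r}{r!}\,e_2 &&\text{for } |z| < c\rho, \label{eq:core}\\
\|D^j(\psi_{\delta,\rho} - \id)\|_{C^0} &\leq C\delta\rho^{r-j} &&\text{for } 0 \leq j \leq r. \label{eq:size}
\end{align}
The second estimate follows by rescaling from $\|\Psi^t - \id\|_{C^r} \leq Ct$.

Given a segment $\sigma$, choose charts $\varphi_j \in \cA$ centered at $x_j$ with $D\varphi_j(0)e_1 = v_j/|v_j|$, for $0 \leq j \leq n$. For small $\rho$, let $\psi^\sigma_{\delta,\rho}$ be the Hamiltonian diffeomorphism of $M$ that equals $\varphi_j\psi_{\delta,\rho}\varphi_j^{-1}$ near $x_j$ for $0 \leq j < n$, and is the identity elsewhere. We call it a \textbf{mark} of amplitude $\delta$, and we set $\psi^\sigma_{\delta,0} := \id$.

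By \eqref{eq:size} and the compactness of $\cA$, a product of marks of amplitude $\delta$ with disjoint supports is within $O(\delta)$ of the identity in $C^r$. The implied constant does not depend on the segments, on their number, or on the radii. Also, $\psi^\sigma_{\delta,\rho} \to \id$ in $C^{r-1}$ as $\rho \to 0$.

\begin{lem}\label{lem:key}
Let $\sigma$ be a $Q$-segment of $f$ with $Q = 2K^2/\delta$. Let $E \supset \sigma$ be a finite set, let $\rho_k \to 0$ be positive, and let $F_k, F \in \cG^\infty$. Assume that:
\begin{enumerate}[(a)]
\item $F_k = f \circ \psi^\sigma_{\delta,\rho_k}$ on a fixed neighborhood of $\sigma$;
\item on each compact set disjoint from $E$, we have $F_k = F$ for large $k$;
\item there are maps $g_k \in \cK_K$, commuting with $F_k$, that converge to $g$ in $C^{r-1}$.
\end{enumerate}
Then $g(\sigma) \cap E \neq \emptyset$.
\end{lem}

\begin{proof}
Suppose that $g(\sigma) \cap E = \emptyset$, and set $T_k := F_k^n$. We will compare the $r$-th derivatives of the identity $g_kT_k = T_kg_k$ at two nearby points. There are four steps.

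\noindent\textbf{Step 1:} We first choose the two points. A mark fixes the points of its segment, so $F_k(x_j) = x_{j+1}$ for $j < n$. Choose $y_k$ so close to $x_0$ that, for each $j < n$, the point $F_k^j(y_k)$ lies in the ball around $x_j$ on which \eqref{eq:core} holds.

Choose $y_k'$ at distance between $\sqrt{\rho_k}$ and $2\sqrt{\rho_k}$ from $x_0$. The maps $F_k$ are uniformly bi-Lipschitz near $\sigma$. So the distance from $F_k^j(y_k')$ to $x_j$ is comparable to $\sqrt{\rho_k}$, and for large $k$ these points avoid the support of the mark.

Each point may be chosen from a set of positive measure. By Rademacher's theorem, we may therefore assume that $D^{r-1}g_k$ is differentiable, with $|D^rg_k| \leq K$, at the four points $y_k$, $y_k'$, $T_k(y_k)$ and $T_k(y_k')$. Here and below we use the charts $\varphi_j$ at $x_j$, and fixed charts from $\cA$ centered at $g(x_0)$ and $g(x_n)$.

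\noindent\textbf{Step 2:} Next we record a chain rule. Suppose that maps $u_k$ converge to $u$ in $C^{r-1}$, that $z_k$ and $z_k'$ converge to the same point, and that $D^ru_k$ exists and is bounded at these points. After passing to a subsequence, define the \emph{jump}
$$[u] := \lim_{k \to \infty}\big(D^ru_k(z_k) - D^ru_k(z_k')\big).$$
Write $[u](\xi)$ for its value on $(\xi, \ldots, \xi)$.

By Fa\`a di Bruno's formula, $D^r(u \circ w)$ is the sum of $D^ru(Dw, \ldots, Dw)$, of $Du \cdot D^rw$, and of a polynomial in derivatives of order less than $r$. Derivatives of order less than $r$ have the same limit at the two points. Since $r \geq 2$, this includes the first derivatives. Hence
\begin{equation}\label{eq:chain}
[u \circ w](\xi) = [u](Dw\,\xi) + Du \cdot [w](\xi),
\end{equation}
where $[u]$ is taken along the images under $w_k$ of the points used for $[w]$.

\noindent\textbf{Step 3:} Now we compute the jump $[T]$ of $T_k$ along $y_k$ and $y_k'$. The smooth map $f$ has zero jump. In the chart $\varphi_j$ we have $v_j = |v_j|e_1$. By \eqref{eq:core} and Step~1, the jump of the mark at $x_j$ therefore takes the value $\delta|v_j|^re_2$ on $v_j$. Repeated use of \eqref{eq:chain} gives
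$$[T](v_0) = \sum_{j=0}^{n-1} \delta|v_j|^r\,Df^{n-j}(x_j)\,e_2.$$
Since $Df^{n-j}(x_j)$ is symplectic and sends $v_j$ to $v_n$, we obtain
\begin{equation}\label{eq:source}
\omega\big(v_n, [T](v_0)\big) = \delta\sum_{j=0}^{n-1}|v_j|^{r+1}.
\end{equation}

\noindent\textbf{Step 4:} Finally we use the commutation relation. By (b), $F_k = F$ on a fixed neighborhood of $g(\sigma)$ for large $k$. Passing to the limit in $F_k(g_k(x_j)) = g_k(x_{j+1})$ gives $F(g(x_j)) = g(x_{j+1})$ for $j < n$. Thus $T_k = F^n$ on a fixed neighborhood of $g(x_0)$, and the jump of $T_k$ there is zero.

Let $[g]_0$ and $[g]_n$ be the jumps of $g_k$ at $x_0$ and $x_n$, taken along the points from Step~1. Both have norm at most $2K$. Applying \eqref{eq:chain} to the two sides of $g_kT_k = T_kg_k$ gives
$$[g]_n(v_n) + Dg(x_n)\,[T](v_0) = DF^n(g(x_0))\,[g]_0(v_0).$$
The first derivative of the same identity gives $Dg(x_n)Df^n(x_0) = DF^n(g(x_0))Dg(x_0)$ in the limit. Therefore
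$$[T](v_0) = Df^n(x_0)\,Dg(x_0)^{-1}[g]_0(v_0) - Dg(x_n)^{-1}[g]_n(v_n).$$
Pair this with $v_n = Df^n(x_0)v_0$ and use \eqref{eq:source}:
\begin{align*}
\delta\sum_{j=0}^{n-1}|v_j|^{r+1} &= \omega\big(v_0, Dg(x_0)^{-1}[g]_0(v_0)\big) - \omega\big(v_n, Dg(x_n)^{-1}[g]_n(v_n)\big)\\
&\leq 2K^2\big(|v_0|^{r+1} + |v_n|^{r+1}\big).
\end{align*}
This contradicts \eqref{eq:segment}.
\end{proof}

\subsection{From bounded shifts to a single iterate}

\begin{lem}\label{lem:connected}
Let $f$ be admissible, and let $g: M \to M$ be continuous. Suppose that for some $N_0$ we have $g(x) \in \{f^m(x) \,|\, |m| \leq N_0\}$ on a dense set of points $x$. Then $g$ is an iterate of $f$.
\end{lem}

\begin{proof}
The finitely many closed sets $Y_m := \{g = f^m\}$, with $|m| \leq N_0$, cover $M$. Let $D$ be the set of periodic points in $M^\circ$ of period at most $2N_0$. By (A1), $D$ is closed and discrete in $M^\circ$. As $\dim M \geq 2$, the set $M^\circ \setminus D$ is connected and dense. The sets $Y_m$ are pairwise disjoint inside it, so one of them contains it and hence equals $M$.
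\end{proof}

\section{Area-preserving maps of compact surfaces}\label{sec:surfaces}

Except in Lemma~\ref{lem:create}, $M$ is a surface in this section.

\subsection{Symmetries are limits of iterates}

\begin{proof}[Proof of Proposition~\ref{prop:main} for surfaces]
Suppose that $\cB := \cB(K,\epsilon)$ has an interior point. We reach a contradiction in three steps.

\noindent\textbf{Step 1:} We begin by fixing constants. The interior of $\cB$ meets $\cG^\infty$ in a non-empty $C^\infty$-open set, so it contains an admissible map $f$. By Theorem~\ref{thm:input}(b), we may also assume that the periodic points of $f$ are dense. By the uniform estimate in \S\ref{subsec:marking}, there is a $\delta \in (0,1]$ such that $f \circ \psi \in \cB$ whenever $\psi$ is a product of marks of amplitude $\delta$ with disjoint supports. Set $Q := 2K^2/\delta$. Choose $N$ as in Lemma~\ref{lem:dichotomy} and $N'$ as in Lemma~\ref{lem:hyperbolic}.

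\noindent\textbf{Step 2:} We next mark finitely many orbits. By (A1), the periodic orbits in $M^\circ \setminus \Lambda_N$ with at least $2N$ points form a countable, possibly finite or empty, list $O_1, O_2, \ldots$. Choose a $Q$-segment $\sigma_i \subset O_i$ of length at most $2N$ for each $i$. Fix $m$, take positive numbers $\rho_k \to 0$, and set
$$F_k := f \circ \prod_{i \leq m}\psi^{\sigma_i}_{\delta,\rho_k}.$$
For large $k$ the supports are disjoint, so $\cS_{K,\epsilon}(F_k)$ contains some map $g_k$. Since $F_k \to f$ in $C^{r-1}$, Lemma~\ref{lem:limit} gives a subsequence converging to some $g^{(m)} \in \cS_{K,\epsilon}(f)$.

Apply Lemma~\ref{lem:key} with $F = f$ and $E = \bigcup_{i \leq m}\sigma_i$. It shows that $g^{(m)}(\sigma_i)$ meets $E$ for each $i \leq m$. By Lemma~\ref{lem:orbits}, $g^{(m)}(\sigma_i) \subset O_i$, so in fact $g^{(m)}(\sigma_i)$ meets $\sigma_i$. Because $g^{(m)}$ commutes with $f$, it follows that $g^{(m)} = f^{n}$ on all of $O_i$, for some $|n| \leq 2N$ depending on $i$ and $m$.

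\noindent\textbf{Step 3:} Let $g \in \cS_{K,\epsilon}(f)$ be a limit point of the sequence $g^{(m)}$, and let $p \in M^\circ$ be periodic. We claim that $g(p) = f^n(p)$ for some $|n| \leq \max(2N,N')$. This follows from Step~2 if $p$ lies on some $O_i$, from Lemma~\ref{lem:hyperbolic} if $p \in \Lambda_N$, and from Lemma~\ref{lem:orbits} if the period of $p$ is less than $2N$. These cases cover all interior periodic points, which are dense. By Lemma~\ref{lem:connected}, $g$ is an iterate of $f$. This contradicts $g \in \cS_{K,\epsilon}(f)$.
\end{proof}

\subsection{Iterates do not accumulate}
The following lemma is classical and holds in every dimension. We include a proof for completeness.

\begin{lem}\label{lem:create}
If $f \in \cG^\infty$ has a periodic point $p \in M^\circ$, then $f$ is a $C^r$ limit of elements of $\cH \cap \cG^\infty$.
\end{lem}

\begin{proof}
All perturbations below are Hamiltonian and supported near $p$. Let $\ell$ be the minimal period of $p$. We may assume that $Df^\ell(p)$ has simple spectrum, which excludes the eigenvalue $1$. If some eigenvalue lies off the unit circle, we are done.

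Otherwise $Df^\ell(p)$ is conjugate to a product of rotations, and we may assume that their angles and $2\pi$ are rationally independent. By the Birkhoff normal form \cite[Appendix~7]{Arnold}, there are Darboux coordinates centered at $p$ in which $f^\ell$ has the same $r$-jet as the time-one map $R$ of a polynomial $h(I)$ in the actions $I = (I_1, \ldots, I_d)$. The germ $R^{-1}f^\ell$ has a generating function that is $O(|z|^{r+2})$. Removing it by a cutoff at radius $\rho$ changes the map by $O(\rho)$ in $C^r$. So we may assume that $f^\ell = R$ near $p$.

Fix a small $I^0$ with positive entries. Add to $h$ an arbitrarily small linear function of $I$, cut off inside the region where $f^\ell = R$, so that $\nabla h(I^0) \in 2\pi\mathbb{Q}^d$. The torus $\{I = I^0\}$ now consists of periodic points. In action-angle coordinates, their linearized return maps are block triangular with identity blocks on the diagonal. A last perturbation at one of these points multiplies its return map by $\operatorname{diag}(\mu\,\mathrm{Id}, \mu^{-1}\mathrm{Id})$, with $\mu \neq 1$ close to $1$. This makes the point hyperbolic.
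\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid} for surfaces]
By Theorem~\ref{thm:input}(b) and Lemma~\ref{lem:create}, the set $\cH \cap \cG^\infty$ is dense in $\cG^r$.
\end{proof}

This completes the proof of Theorem~\ref{thm:surface}.

\subsection{Smooth maps of surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
Let $f$ be admissible and satisfy the conclusions of Theorem~\ref{thm:input}(b) and (c). By Lemma~\ref{lem:orbits}, each $C^1$ diffeomorphism commuting with $f$ acts on each interior periodic orbit as an iterate of $f$. Any two such diffeomorphisms therefore commute on a dense set, and hence everywhere.

Let $\mu_i$ be the measures from Theorem~\ref{thm:input}(c). The boundary is closed and has zero area, so $\mu_i(\partial M) \to 0$. The restrictions of the $\mu_i$ to $M^\circ$ thus converge weakly to the normalized area. They are invariant under the centralizer, and so is their limit.
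\end{proof}

\section{Symplectic maps of closed manifolds}\label{sec:closed}

Except in \S\ref{subsec:tame}, $M$ is closed in this section.

\subsection{Symmetries are limits of iterates}
In \S\ref{sec:surfaces}, periodic data prevented a symmetry from sending one marked segment to another. We now get the same effect from the order in which the marks shrink.

\begin{proof}[Proof of Proposition~\ref{prop:main} for closed manifolds]
Suppose that $\cB(K,\epsilon)$ has an interior point. Choose an admissible map $f$ in its interior, and constants $\delta$, $Q$, $N$ and $N'$, as in Step~1 of the proof for surfaces. We no longer assume that periodic points are dense.

\noindent\textbf{Step 1:} We first select the orbits to be marked. Orbits are countable, and only finitely many have fewer than $2N$ points. So the open set $M \setminus \Lambda_N$ has a countable dense subset $\{z_i\}$ whose points lie on distinct orbits, each with at least $2N$ points. By Lemma~\ref{lem:dichotomy}, the orbit of $z_i$ contains a $Q$-segment $\sigma_i$ of length at most $2N$.

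Fix $m$, and choose $\rho_* > 0$ so small that the marks of radius at most $\rho_*$ on $\sigma_1, \ldots, \sigma_m$ are supported in fixed disjoint balls. For $0 \leq l \leq m$ and $\rho_1, \ldots, \rho_l \in (0,\rho_*]$, set
$$F_{\rho_1, \ldots, \rho_l} := f \circ \prod_{i \leq l}\psi^{\sigma_i}_{\delta,\rho_i}.$$
All these maps lie in $\cB(K,\epsilon)$.

\noindent\textbf{Step 2:} We prove the following claim by downward induction on $l$. \emph{For all $\rho_1, \ldots, \rho_l \in (0,\rho_*]$, there is a map $g \in \cS_{K,\epsilon}(F_{\rho_1, \ldots, \rho_l})$ with $g(\sigma_i) \cap \sigma_i \neq \emptyset$ for $l < i \leq m$.}

For $l = m$ the claim says only that the set is non-empty. Assume it for some $l \geq 1$. Fix $\rho_1, \ldots, \rho_{l-1}$, and let $\rho_l$ run through a sequence tending to $0$. The corresponding maps converge in $C^{r-1}$ to $F := F_{\rho_1, \ldots, \rho_{l-1}}$. By Lemma~\ref{lem:limit}, the symmetries given by the claim have a subsequence converging to some $g \in \cS_{K,\epsilon}(F)$. The conditions for $i > l$ pass to the limit, since the sets $\sigma_i$ are finite. The marks with $i < l$ are held fixed, so Lemma~\ref{lem:key} applies with $E = \sigma_l$. It gives $g(\sigma_l) \cap \sigma_l \neq \emptyset$, which completes the induction.

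The case $l = 0$ provides $g^{(m)} \in \cS_{K,\epsilon}(f)$ such that, for each $i \leq m$, we have $g^{(m)}(z_i) = f^n(z_i)$ for some $|n| \leq 2N$. A limit point $g \in \cS_{K,\epsilon}(f)$ of the sequence $g^{(m)}$ has this property for every $i$.

\noindent\textbf{Step 3:} It remains to treat the interior $U$ of $\Lambda_N$. By Poincar\'e recurrence, recurrent points are dense in $U$. They belong to the hyperbolic set $X_N$, so the Anosov closing lemma \cite{KH} approximates each of them by periodic points. Hence periodic points are dense in $U$. At these points Lemma~\ref{lem:hyperbolic} gives $g(p) = f^n(p)$ with $|n| \leq N'$.

The set $U \cup (M \setminus \Lambda_N)$ is dense in $M$. By Lemma~\ref{lem:connected}, $g$ is an iterate of $f$, which contradicts $g \in \cS_{K,\epsilon}(f)$.
\end{proof}

\subsection{Iterates do not accumulate}
We need three facts. For the flux homomorphism, see \cite[Chapter~10]{MS}.
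\begin{itemize}
\item The endpoint of a symplectic isotopy starting at the identity and having zero flux is Hamiltonian \cite{MS}.
\item The fluxes of loops of symplectic diffeomorphisms form a discrete subgroup of $H^1(M;\bR)$, called the flux group \cite{Ono}.
\item Every Hamiltonian diffeomorphism of a closed symplectic manifold has a fixed point \cite{FO, LT}.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:rigid} for closed manifolds]
Let $f \in \cG^r$ be rigid. By Lemma~\ref{lem:create}, it is enough to find, in any neighborhood $\mathcal{U}$ of $f$, an element of $\cG^\infty$ with a periodic point. If $\cG^\infty = \Ham(M,\omega)$, this follows from the third fact above. So assume that $\cG^\infty = \Diff^\infty(M,\omega)$.

For $\xi \in H^1(M;\bR)$, let $\chi_\xi$ be the time-one map of the symplectic vector field dual to the harmonic representative of $\xi$. The corresponding isotopy has flux $\xi$. Choose a neighborhood $\mathcal{V}$ of $f$ and a number $\eta > 0$ such that every $f_1 \in \mathcal{V}$ is homotopic to $f$ and satisfies $f_1\chi_\xi \in \mathcal{U}$ whenever $|\xi| < \eta$.

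By rigidity and Lemma~\ref{lem:smoothing}, we can choose $n \geq 1$ and a smooth $f_1 \in \mathcal{V}$ such that $h := f_1^n$ is as $C^1$-close to the identity as we wish. Weinstein's neighborhood theorem then gives a symplectic isotopy $h_t$ from $\id$ to $h$ whose flux $c$ is as small as we wish. In particular, we may assume that $|c| < \eta$.

The isotopy $f_1^{-1}h_tf_1$ has the same endpoints as $h_t$, and its flux is $f_1^*c = f^*c$. So $f^*c - c$ lies in the flux group. By discreteness, it vanishes if $c$ is small enough.

Set $\xi := -c/n$ and $f_2 := f_1\chi_\xi \in \mathcal{U}$. Then
$$f_2^n = h \circ \big(f_1^{-(n-1)}\chi_\xi f_1^{n-1}\big) \circ \cdots \circ \big(f_1^{-1}\chi_\xi f_1\big) \circ \chi_\xi$$
is the endpoint of a symplectic isotopy with flux $c + \sum_{i=0}^{n-1}(f_1^i)^*\xi = c + n\xi = 0$. Hence $f_2^n$ is Hamiltonian and has a fixed point.
\end{proof}

This completes the proof of Theorem~\ref{thm:closed}.

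\subsection{Smooth maps with controlled symmetries}\label{subsec:tame}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Take $\cG^\infty = \Diff^\infty(M,\omega)$. For $m \geq 2$, let $\cB_m$ be the set of $f \in \cG^\infty$ that commute with a smooth diffeomorphism $g$ satisfying
$$\|Dg^{-1}\| \leq m, \qquad \inf_n d_1(g,f^n) \geq 1/m, \qquad \|g\|_k \leq \Phi_k(\|f\|_k) \text{ for all } k \geq m.$$
By the Arzel\`a--Ascoli theorem, $\cB_m$ is closed in the $C^\infty$ topology.

Suppose that $\cB_m$ has an interior point. Then for some $r \geq m$ it contains all smooth maps in a non-empty open set $\mathcal{U} \subset \cG^r$, and we may assume that $\Phi_r(\|f\|_r)$ is bounded on $\mathcal{U}$. These smooth maps lie in $\cB(K,1/m)$ for a single $K$. That set is closed, so it contains $\mathcal{U}$, contrary to Proposition~\ref{prop:main}. Thus every $\cB_m$ is nowhere dense.

Proposition~\ref{prop:rigid} holds for every $r$, so every smooth rigid map lies in the $C^\infty$ closure of the open set $\cH \cap \cG^\infty$. As before, it follows that a $C^\infty$-generic map is not rigid. If $f$ is not rigid and lies in no $\cB_m$, then any $g$ as in the theorem is a $C^1$ limit of iterates of $f$, and hence is itself an iterate.
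\end{proof}

\begin{rem}
The obstacle to the full statement for $r = \infty$ is visible in this proof. Without the functions $\Phi_k$, a Baire category argument bounds only finitely many derivatives of $g$ on a neighborhood of $f$. That neighborhood may constrain many more derivatives of $f$, while Lemma~\ref{lem:key} needs the two orders to agree.
\end{rem}

\end{document}
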